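\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\K{\mathcal{K}}
\newcommand\B{\mathcal{B}}
\newcommand\D{\mathcal{D}}
\newcommand\RR{\mathcal{R}}
\newcommand\1{\mathbf{1}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Helmholtz equation above a Lipschitz graph]{Rellich's theorem and the Sommerfeld radiation condition above an arbitrary Lipschitz graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for the Helmholtz equation in a domain that agrees, outside a ball, with the region above a Lipschitz graph. The graph may have any Lipschitz constant, may be unbounded above and below, and need have no asymptotic shape. Inside the ball the domain is arbitrary. We show that the problem is well posed under the Sommerfeld radiation condition, at every frequency and in every dimension, and that the Dirichlet Laplacian has purely absolutely continuous spectrum.

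The main step is a uniqueness theorem of Rellich type. It uses the equation and the boundary condition only in a cone slightly wider than a half space, and it also applies to two media separated by a Lipschitz graph.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq 2$, be an unbounded connected open set and let $k>0$. We are concerned with the Dirichlet problem
\begin{equation}\label{eqn:problem}
\Delta u+k^2u=f\text{ in }\Omega,\qquad u=0\text{ on }\partial\Omega,
\end{equation}
subject to the Sommerfeld radiation condition in its averaged form
\begin{equation}\label{eqn:Sommerfeld}
\lim_{T\to\infty}\frac1T\int_{\Omega\cap B_T}|\partial_ru-iku|^2=0.
\end{equation}
Points of $\R^d$ are written $X=(x,y)$ with $x\in\R^{d-1}$ and $y\in\R$. We put $r=|X|$ and $B_T=\{r<T\}$. Functions on $\Omega$ are extended by zero, and the boundary condition means that $\theta u\in H^1_0(\Omega)$ for all $\theta\in C_0^\infty(\R^d)$.

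If $\partial\Omega$ is bounded, this problem is uniquely solvable for every~$k$. If $\partial\Omega$ is unbounded, uniqueness can fail, and the question of which unbounded boundaries preserve it goes back to Rellich \cite{Rel43}. We answer this question for all boundaries that are Lipschitz graphs near infinity.

A \emph{Lipschitz graph domain} is a set
\begin{equation}\label{eqn:V}
V=\{(x,y):y>\varphi(x)\},\qquad |\varphi(x)-\varphi(x')|\leq M|x-x'|,
\end{equation}
where we may and do take $M\geq 1$. We measure data and solutions in the norms of Agmon and H\"ormander \cite{AgmH76},
\begin{gather*}
\|f\|_{\B}=\|f\|_{L^2(B_1)}+\sum_{j=1}^\infty 2^{j/2}\|f\|_{L^2(B_{2^j}\setminus B_{2^{j-1}})},\\
N(u)=\sup_{T\geq 1}\biggl(\frac1T\int_{B_T}|u|^2+|\nabla u|^2\biggr)^{1/2}.
\end{gather*}
Our main result is as follows.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^d$ be a connected open set such that $\Omega\setminus B_{R_0}=V\setminus B_{R_0}$ for some $R_0\geq 1$ and some Lipschitz graph domain~$V$.

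Then for every $k>0$ and every function $f$ on $\Omega$ with $\|f\|_\B<\infty$, the problem \eqref{eqn:problem}--\eqref{eqn:Sommerfeld} has exactly one solution~$u$. It satisfies
\begin{equation}\label{eqn:main}
N(u)\leq C\|f\|_{\B},\qquad
\lim_{T\to\infty}\frac1T\int_{B_T}\Bigl|\nabla u-ik\frac Xr u\Bigr|^2=0,
\end{equation}
where $C$ depends only on $\Omega$ and on positive upper and lower bounds for~$k$. The solutions $u_\eta\in H^1_0(\Omega)$ of $\Delta u_\eta+(k^2+i\eta)u_\eta=f$ converge to $u$ in $H^1_{loc}(\R^d)$ as $\eta\to0^+$.

Furthermore, the Dirichlet Laplacian of $\Omega$ has no eigenvalues and no singular continuous spectrum.
\end{thm}

No regularity of $\partial\Omega\cap B_{R_0}$ is required; it may contain obstacles, overhangs and cavities. The function $\varphi$ may be, for example, $|x|\sin\log|x|$. In that case $V$ contains no half space, lies in no half space, and has boundary pieces facing the origin at every scale.

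The uniqueness statement rests on the following theorem, in which nothing at all is assumed below a downward cone.

\begin{thm}\label{thm:Rellich}
Let $V$ be either $\R^d$ or the domain \eqref{eqn:V}. Let $q$ be a bounded measurable function on $\R^d$ such that
\begin{equation}\label{eqn:q}
q\geq q_0>0,\qquad q(x+x',y+y')\geq q(x,y)\text{ whenever }y'\geq M|x'|.
\end{equation}
Let $\Sigma=\{(x,y):y>y_0-\sigma|x|\}$, where $y_0\in\R$ and $\sigma>0$.

Suppose that $u\in H^1_{loc}(\Sigma)$, that $u=0$ almost everywhere in $\Sigma\setminus V$, that $\Delta u+qu=0$ in $\Sigma\cap V$, and that
\begin{equation}\label{eqn:small}
\lim_{T\to\infty}\frac1T\int_{\Sigma\cap B_T}|u|^2=0.
\end{equation}
Then $u=0$ in $\Sigma$.
\end{thm}

The case used in Theorem~\ref{thm:main} is $q=k^2$. The requirement $\sigma>0$ is necessary: if $g$ is smooth and compactly supported in $\{|\xi|>k\}$, then
\[
u(x,y)=\int_{\R^{d-1}} e^{i\xi\cdot x-y\sqrt{|\xi|^2-k^2}}\,g(\xi)\,d\xi
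\]
is a square integrable solution in $\{y>0\}$. The fundamental solution with pole outside $\overline\Sigma$ shows that boundedness of the averages in \eqref{eqn:small} would not suffice.

We next describe earlier work. Rellich \cite{Rel43} proved his uniqueness theorem in the exterior of a ball. He also excluded eigenvalues in certain semi-infinite domains, under a sign condition on one component of the normal along the \emph{entire} boundary. Jones \cite{Jon53} treated domains that are conical at infinity. Later results for infinite boundaries, such as those of Eidus \cite{Eid62} and of D'Ancona and Racke \cite{DAnR12}, impose conditions of star-shaped or repulsive type. Ito and Skibsted \cite{ItoS20} prove Rellich's theorem and radiation bounds on ends that carry a suitably convex escape function tending to infinity. Some geometric hypothesis is needed: examples of Dirichlet eigenvalues embedded in the essential spectrum were given by Witsch \cite{Wit90} and, in domains containing arbitrarily large balls, by Krej\v ci\v r\'\i k and Lotoreichik \cite{KreL22}.

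A second group of results concerns rough surfaces, that is, boundaries lying between two horizontal planes. Chandler-Wilde and Monk \cite{ChaM05} proved well posedness at all frequencies when the whole domain is invariant under upward translation. Their radiation condition is formulated in terms of the Fourier transform on a plane above the surface; see also \cite{ChaE10}. Hu, Lu and Rathsfeld \cite{HuLR21} obtained a Sommerfeld condition above bounded graphs in the plane. For local perturbations that are not graphs these uniqueness proofs break down. For instance, in the work of Hu and Kirsch \cite{HuK24A,HuK24B} on locally perturbed periodic curves, the absence of square integrable solutions is a hypothesis. Theorem~\ref{thm:main} verifies it, for the Dirichlet condition, whenever the unperturbed curve is a Lipschitz graph.

The closest predecessor of Theorem~\ref{thm:Rellich} is due to Bonnet-Ben Dhia, Fliss, Hazard and Tonnoir \cite{BonFHT16}. It is the case where $V=\R^d$, $q$ is constant and $u\in L^2(\Sigma)$. Their method uses Fourier representations in half spaces, and was extended to junctions of stratified media in \cite{AlHBFH25}. Such representations are not available if a rough boundary passes through the cone. To our knowledge, for unbounded $\varphi$ the solvability of \eqref{eqn:problem}--\eqref{eqn:Sommerfeld} is new even when $\Omega=V$.

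Our proofs use several known techniques. The sign of the boundary term in Rellich's identity is obtained from one-sided deformations, as in Savar\'e \cite{Sav98}. The passage from exponential decay to faster decay and then to vanishing follows the scheme of Froese and Herbst \cite{FroH82}. The a priori estimate of Lemma~\ref{lem:apriori} uses the radial multipliers of Morawetz \cite{Mor68} and Perthame and Vega \cite{PerV99} together with a vertical one; a similar combination was used by Fouassier \cite{Fou05}.

There are two obstacles particular to Lipschitz graphs. First, a weight is guaranteed to give a boundary term of the right sign only if its gradient is nearly vertical. Such a weight is bounded above on a downward cone, and that cone may meet $V$ in an unbounded set. Thus we have no escape function tending to infinity in~$V$. We use instead the weights $y+\eps r$. The resulting estimates degenerate along the cone $y+\eps r=0$, and we control the loss by a slower weight on a wider cone and iterate. Second, the usual proof of the radiation condition produces a boundary term of the wrong sign, which we can bound but cannot make small uniformly in~$\eta$. We avoid this by pairing $u_\eta$ with its limit $u$ rather than with itself.

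\subsection{Further consequences of Theorem~\ref{thm:Rellich}}

The absence of eigenvalues persists under some perturbations that are not local.

\begin{cor}
Let $V$ and $\Sigma$ be as in Theorem~\ref{thm:Rellich}. If $\Omega$ is any connected open set with $\Omega\cap\Sigma=V\cap\Sigma$, then the Dirichlet Laplacian of $\Omega$ has no eigenvalues.
\end{cor}

Indeed, an eigenvalue is necessarily positive. The eigenfunction vanishes in $\Omega\cap\Sigma$ by Theorem~\ref{thm:Rellich} and is analytic in~$\Omega$.

We also obtain a result for penetrable interfaces with buried inhomogeneities.

\begin{cor}
Let $V$ be a Lipschitz graph domain and let $k_\pm>0$. Let $p\in L^\infty(\R^d)$ agree with $k_+^2\1_V+k_-^2\1_{\R^d\setminus V}$ outside a ball. If $u\in H^1_{loc}(\R^d)$, $\Delta u+pu=0$ in~$\R^d$, and $\int_{B_T}|u|^2=o(T)$, then $u=0$.
\end{cor}

To see this, reflect in $y$ if necessary so that $k_+\geq k_-$. Then $q=k_+^2\1_V+k_-^2\1_{\R^d\setminus V}$ satisfies \eqref{eqn:q}. Apply the case of Theorem~\ref{thm:Rellich} with no boundary, with $\Sigma$ disjoint from the ball, and then unique continuation.

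\subsection{Outline of the paper}

In Section~\ref{sec:preliminaries} we establish the multiplier inequalities used throughout and state a decay lemma. That lemma is proved in Section~\ref{sec:decay}, and Theorem~\ref{thm:Rellich} is deduced from it in Section~\ref{sec:Rellich}. In Section~\ref{sec:main} we prove the resolvent estimate and the radiation condition, and so obtain Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:preliminaries}

In Sections~\ref{sec:preliminaries}--\ref{sec:Rellich}, $V$ and $q$ are as in Theorem~\ref{thm:Rellich}. The letter $C$ stands for positive constants that may differ between occurrences. We write $e=(0,\dots,0,1)$ and $\widehat X=X/r$. We let $\Pi$ be the orthogonal projection onto $\widehat X^\perp$ and put $\nabla_\perp=\Pi\nabla$. We fix a smooth radial function $0\leq\zeta\leq1$, supported in $B_2$ and equal to $1$ in $B_1$, and set $\zeta_L(X)=\zeta(X/L)$.

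Let $\K$ be the closed convex cone $\{(x,y):y\geq M|x|\}$ and let $\Lambda=M+1$. Then
\begin{equation}\label{eqn:cone}
V+\K\subset V,\qquad \Lambda e+\xi\in\K\text{ for all }\xi\in\R^d\text{ with }|\xi|\leq1.
\end{equation}

\begin{dfn}
If $U\subset\R^d$ is open, then $\D(U)$ is the space of all $u\in H^1_{loc}(U)$ such that $u=0$ almost everywhere in $U\setminus V$ and such that the Laplacian of $u$ in $U\cap V$, extended by zero, lies in $L^2_{loc}(U)$. This extension is denoted by $\Delta u$.
\end{dfn}

The space $\D(U)$ is preserved by multiplication by smooth functions. A function in $H^1(\R^d)$ that vanishes outside $V$ lies in $H^1_0(V)$, as one sees by translating upward and mollifying. Thus, if $u\in\D(U)$, then
\begin{equation}\label{eqn:Green}
\int\nabla u\cdot\nabla\bar v=-\int \bar v\,\Delta u
\end{equation}
for all compactly supported $v\in H^1(U)$ that vanish outside~$V$. In particular, for real $m\in C_0^\infty(U)$,
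\begin{equation}\label{eqn:energy}
\int m|\nabla u|^2=\frac12\int|u|^2\Delta m-\re\int m\,\bar u\,\Delta u .
\end{equation}
Formula~\eqref{eqn:Green} also gives the Caccioppoli inequality in every ball contained in~$U$, whether or not the ball meets $\partial V$.

For $u,v\in\D(U)$ and $Z\in C_0^\infty(U;\mathbb C^d)$, define
\begin{multline}\label{eqn:R}
\RR_Z(u,v)=\int(\Div Z)\nabla u\cdot\nabla\bar v
-\sum_{a,b}\int(\partial_aZ_b+\partial_bZ_a)\,\partial_au\,\partial_b\bar v\\
-\int(\Delta u)\,Z\cdot\nabla\bar v-\int(Z\cdot\nabla u)\,\Delta\bar v .
\end{multline}
If $V$ is smooth with outer normal $\nu$, this equals $-\int_{\partial V}(Z\cdot\nu)\,\partial_\nu u\,\partial_\nu\bar v$. We will need only the following properties, which require no boundary regularity.

\begin{lem}\label{lem:R}
Let $u,v\in\D(U)$. If $Z$ takes values in $\K$, then $\RR_Z(u,u)\geq0$. Consequently there is a nonnegative Radon measure $\mu_u$ on $U$ such that $\RR_{\psi e}(u,u)=\int\psi\,d\mu_u$ for all $\psi\in C_0^\infty(U)$.

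If $Z$ is complex valued and $|Z|\leq\psi\in C_0^\infty(U)$, then
\begin{equation}\label{eqn:CS}
|\RR_Z(u,v)|\leq 2\Lambda\biggl(\int\psi\,d\mu_u\biggr)^{1/2}\biggl(\int\psi\,d\mu_v\biggr)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $Z$ take values in $\K$. For small $s>0$, the map $\Psi_s(X)=X+sZ(X)$ is a diffeomorphism, and $\Psi_s(V)\subset V$ by \eqref{eqn:cone}. Hence $u_s=u\circ\Psi_s^{-1}$ vanishes outside~$V$. Also $u_s-u$ has compact support in~$U$. By convexity and \eqref{eqn:Green},
\[
\int|\nabla u_s|^2-|\nabla u|^2\geq2\re\int\nabla u\cdot\nabla(\overline{u_s-u})=-2\re\int(\overline{u_s-u})\,\Delta u.
\]
Divide by $s$ and let $s\to0^+$. Since $(u_s-u)/s\to-Z\cdot\nabla u$ in $L^2$, the right side tends to $2\re\int(\Delta u)Z\cdot\nabla\bar u$. By a change of variables, the left side tends to the first line of \eqref{eqn:R} with $v=u$. Thus $\RR_Z(u,u)\geq0$. A nonnegative distribution is a measure, and so $\mu_u$ exists.

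If $Z$ is real and $|Z|\leq\psi$, then $\Lambda\psi e\pm Z$ takes values in~$\K$. Thus the Hermitian form $\RR_Z$ satisfies $|\RR_Z(w,w)|\leq\Lambda\RR_{\psi e}(w,w)$ for all $w\in\D(U)$. Polarization gives \eqref{eqn:CS} with constant~$\Lambda$. For complex $Z$, separate real and imaginary parts.
\end{proof}

For a real vector field $Z$ we write
\[
Aw=2Z\cdot\nabla w+(\Div Z)w,\qquad \nabla Z[\xi]=\re\sum_{a,b}\partial_aZ_b\,\xi_a\bar\xi_b .
\]
Then $\re(w\overline{Aw})=\Div(|w|^2Z)$. So for real smooth $p$, and $Z$ or $w$ compactly supported,
\begin{equation}\label{eqn:p}
\re\int p\,w\,\overline{Aw}=-\int(Z\cdot\nabla p)|w|^2.
\end{equation}
Using \eqref{eqn:energy} with $m=\Div Z$, we may rewrite \eqref{eqn:R} as
\begin{equation}\label{eqn:R:2}
\RR_Z(w,w)=-2\int\nabla Z[\nabla w]+\frac12\int|w|^2\Delta\Div Z-\re\int(\Delta w)\overline{Aw}.
\end{equation}
Suppose that $Z$ takes values in~$\K$. If $p$ is a mollification of $q$, then $Z\cdot\nabla p\geq0$ by \eqref{eqn:q}. Passing to the limit in \eqref{eqn:p} gives $\re\int qw\overline{Aw}\leq0$. Therefore
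\begin{equation}\label{eqn:Morawetz}
2\int\nabla Z[\nabla w]+\re\int(\Delta w+qw)\overline{Aw}\leq\frac12\int|w|^2\Delta\Div Z
\end{equation}
for all $w\in\D(U)$ and all $Z\in C_0^\infty(U;\K)$. If $w$ has compact support in~$U$, then $Z$ need not.

For $0<\eps\leq1/\Lambda$, let
\[
\rho_\eps(X)=y+\eps r,\qquad \Gamma_\eps=\{\rho_\eps>0\}=\bigl\{y>-\eps(1-\eps^2)^{-1/2}|x|\bigr\}.
\]
The function $\rho_\eps$ is convex, $\rho_\eps\leq 3r/2$, and for $X\neq0$ we have
\begin{equation}\label{eqn:rho}
\nabla\rho_\eps=e+\eps\widehat X=\frac{\rho_\eps}r\widehat X+\Pi e\in\K,\qquad
\nabla^2\rho_\eps=\frac\eps r\,\Pi .
\end{equation}
In the next lemma we average over the aperture of the cone. Averaging over a family of cones was used to prove decay, in a different setting, by Dahlberg and Kenig \cite{DahK90}.

\begin{lem}\label{lem:cone}
Let $0<\eps<\eps'\leq1/\Lambda$. There are positive constants $c$ and $C$, depending only on $\eps$, $\eps'$, $d$ and $q_0$, with the following property. Let $T\geq1$ and $U=\Gamma_{\eps'}\cap\{r>cT\}$. If $u\in\D(U)$ and $\int_{U\cap B_L}|\nabla u|^2=o(L)$ as $L\to\infty$, then
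\[
\int_{\Gamma_\eps\cap\{T<r<2T\}}|u|^2\leq CT\int_U\Bigl(\frac{|u|^2}{r^3}+|\Delta u+qu|\,(|u|+|\nabla u|)\Bigr).
\]
\end{lem}

\begin{proof}
Choose $\eps<\eps_1<\eps_2<\eps'$ and let $c=(\eps_2-\eps_1)/8$. Let $\chi\in C_0^\infty((\eps_2,\eps'))$ be nonnegative with integral~$1$. Let $g$ be smooth and convex on $\R$, with $g=0$ on $(-\infty,2c]$, with $g''>0$ on $[4c,\infty)$, and with $g'$ bounded. Define
\[
h(X)=\int g(\rho_\theta(X))\,\chi(\theta)\,d\theta=\int_0^\infty g(s)\,\frac1r\,\chi\Bigl(\frac{s-y}r\Bigr)\,ds .
\]
By the first formula, $h$ is smooth and convex, is supported in $\Gamma_{\eps'}\cap\{r>c\}$, and has $\nabla h\in\K$. In the second formula the kernel is homogeneous of degree $-1$ in $(s,X)$ and vanishes for $s\geq 2r$, while $g(s)\leq Cs$. Hence $|\nabla^jh|\leq Cr^{1-j}$ for $1\leq j\leq4$.

Let $K=\overline{\Gamma_{\eps_1}}\cap\{1/2\leq r\leq3\}$. If $X\in K$ and $\theta>\eps_2$, then $\rho_\theta(X)\geq4c$. By \eqref{eqn:rho}, the Hessian
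\[
g''(\rho_\theta)\nabla\rho_\theta\otimes\nabla\rho_\theta+g'(\rho_\theta)\frac\theta r\,\Pi
\]
of $g(\rho_\theta)$ is then positive definite, because $\nabla\rho_\theta\cdot\widehat X>0$. Since $K$ is compact, $\nabla^2h\geq C^{-1}I$ on~$K$.

Apply \eqref{eqn:Morawetz} with $w=u$ and $Z(X)=\zeta_L(X)(\nabla h)(X/T)$. We have $|\Delta\Div Z|\leq Cr^{-3}$ and $|Au|\leq C(|u|+|\nabla u|)$. The part of $\nabla Z[\nabla u]$ in which $\zeta_L$ is differentiated contributes at most $CL^{-1}\int_{U\cap B_{2L}}|\nabla u|^2$. Letting $L\to\infty$, we obtain
\[
\frac1T\int_{TK}|\nabla u|^2\leq C\int_U\Bigl(\frac{|u|^2}{r^3}+|\Delta u+qu|\,(|u|+|\nabla u|)\Bigr).
\]
Now use \eqref{eqn:energy} with a cutoff $0\leq m\leq 1$ that is supported in $TK$, equals $1$ on $\Gamma_\eps\cap\{T<r<2T\}$, and satisfies $|\Delta m|\leq CT^{-2}$. This gives
\[
q_0\int m|u|^2\leq\int_{TK}\bigl(|\nabla u|^2+CT^{-2}|u|^2+|\Delta u+qu|\,|u|\bigr),
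\]
and the lemma follows.
\end{proof}

Most of the work in proving Theorem~\ref{thm:Rellich} lies in the following statement.

\begin{lem}\label{lem:decay}
Let $u$ be as in Theorem~\ref{thm:Rellich}, with $y_0=0$. Then $e^{\alpha y}u\in L^2(\{y>0\})$ for every $\alpha>0$.
\end{lem}

\section{Proof of Lemma~\ref{lem:decay}}\label{sec:decay}

Fix $\eps_*>0$ such that $4\eps_*\leq1/\Lambda$ and $\Gamma_{4\eps_*}\subset\Sigma$. In this section, constants denoted by $C$ may depend on $u$, $q$, $d$ and $\eps_*$. They do not depend on the weights or on $\eps\in[\eps_*,3\eps_*]$.

\subsection{Polynomial decay}

Suppose that $s\leq 1$ and that
\[
\int_{\Gamma_\eps\cap\{T<r<2T\}}|u|^2=O(T^s)\quad\text{as $T\to\infty$, for each }\eps<4\eps_* .
\]
By \eqref{eqn:small} this is true for $s=1$. By \eqref{eqn:small} and the Caccioppoli inequality, Lemma~\ref{lem:cone} applies to $u$ whenever $\eps<\eps'<4\eps_*$. It shows that the same statement holds with $s-2$ in place of~$s$. By induction, $u\in L^2(\Gamma_{3\eps_*})$, and for each $s>0$ there is a $C_s$ such that
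\begin{equation}\label{eqn:polynomial}
\int_{\Gamma_{3\eps_*}\cap\{r>T\}}|u|^2\leq C_sT^{-s}\qquad\text{for all }T\geq1.
\end{equation}

\subsection{A degenerate weighted inequality}

\begin{lem}\label{lem:weighted}
There are constants $C_1$ and $C_2$ with the following property. Let $\eps_*\leq\eps\leq3\eps_*$, and write $\rho=\rho_\eps$ and $t=\rho/r$. Let $0<\beta\leq\alpha$, and let $\Phi$ be a smooth function on $[0,\infty)$ with
\begin{equation}\label{eqn:Phi}
\Phi(0)=0,\quad 0\leq\Phi'(s)\leq\alpha,\quad s|\Phi''(s)|\leq\beta,\quad s^2|\Phi'''(s)|\leq\beta.
\end{equation}
If $e^{\Phi(\rho)}u\in L^2(\Gamma_\eps)$, then
\begin{equation}\label{eqn:weighted}
\int_{\{\rho>2\}}\Bigl(t^3-C_1\Bigl(\alpha\beta+\frac\alpha\rho+\frac1{\rho^2}\Bigr)\Bigr)e^{2\Phi(\rho)}|u|^2\leq C_2(1+\alpha)^2e^{4\alpha}.
\end{equation}
\end{lem}

\begin{proof}
Let $\phi=\Phi(\rho)$. Balls of radius $1/2$ centered in $\{\rho>1\}$ lie in $\Gamma_\eps$. By the Caccioppoli inequality in these balls, $e^\phi\nabla u\in L^2(\{\rho>1\})$ and $\|\nabla u\|_{L^2(\{\rho>1\})}\leq C$.

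Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
\[
\theta=\chi(\rho)\zeta_L,\qquad w=\theta e^\phi u,\qquad Z=\rho\nabla\rho,\qquad\gamma=\Phi'(\rho)/\rho.
\]
Then $w$ has compact support in $\Gamma_\eps$. In $\Gamma_\eps$ we have $Z\in\K$, $\gamma\geq0$ and $\nabla\phi=\gamma Z$. With $F=e^\phi(2\nabla\theta\cdot\nabla u+u\Delta\theta)$, we compute that
\begin{equation}\label{eqn:conjugated}
\begin{aligned}
\Delta w+qw&=-|\nabla\phi|^2w+2\nabla\phi\cdot\nabla w+(\Delta\phi)w+F\\
&=\gamma Aw+\bigl(Z\cdot\nabla\gamma-|\nabla\phi|^2\bigr)w+F.
\end{aligned}
\end{equation}
Insert this in \eqref{eqn:Morawetz}, use \eqref{eqn:p}, and discard the nonnegative term $\int\gamma|Aw|^2$. We obtain
\begin{equation}\label{eqn:commutator}
2\int\nabla Z[\nabla w]\leq\int\Bigl(\frac12\Delta\Div Z-Z\cdot\nabla|\nabla\phi|^2+(Z\cdot\nabla)^2\gamma\Bigr)|w|^2+\int|F|\,|Aw| .
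\end{equation}

We estimate the three coefficients. Since $Z$ is homogeneous of degree one, $|\Delta\Div Z|\leq Cr^{-2}\leq C\rho^{-2}$. Let $G=Z\cdot\nabla|\nabla\rho|^2$. By \eqref{eqn:rho}, $G=2\eps t|\Pi e|^2$, and so $0\leq G\leq C$. Thus
\[
-Z\cdot\nabla|\nabla\phi|^2=-2\rho\,\Phi'\Phi''|\nabla\rho|^4-(\Phi')^2G\leq C\alpha\beta .
\]
Regarding $\gamma$ as a function of $\rho$, we have $\rho|\gamma'|+\rho^2|\gamma''|\leq C\alpha/\rho$ by \eqref{eqn:Phi}. Hence
\[
(Z\cdot\nabla)^2\gamma=\rho(\rho\gamma')'|\nabla\rho|^4+\rho\gamma'G\leq C\alpha/\rho .
\]

We now bound the left side of \eqref{eqn:commutator} from below. By \eqref{eqn:rho}, for $\xi\in\mathbb C^d$,
\[
\nabla Z[\xi]=|\nabla\rho\cdot\xi|^2+\eps t|\Pi\xi|^2,\qquad t\,|\widehat X\cdot\xi|\leq|\nabla\rho\cdot\xi|+|\Pi\xi|.
\]
Since $0<t\leq3/2$ and $\eps\geq\eps_*$, it follows that $t^3|\xi|^2\leq C\,\nabla Z[\xi]$. Next, \eqref{eqn:energy} with $m=t^3$ and the first line of \eqref{eqn:conjugated} give
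\[
\int t^3|\nabla w|^2=\int\Bigl(t^3(q+|\nabla\phi|^2)+\frac12\Delta(t^3)+\nabla(t^3)\cdot\nabla\phi\Bigr)|w|^2-\re\int t^3\bar wF.
\]
The function $t^3$ is homogeneous of degree zero, so $|\Delta(t^3)|\leq C\rho^{-2}$ and $|\nabla(t^3)\cdot\nabla\phi|\leq C\alpha/\rho$. Combining these estimates and using $q\geq q_0$, we find that
\[
\int t^3|w|^2\leq C_1\int\Bigl(\alpha\beta+\frac\alpha\rho+\frac1{\rho^2}\Bigr)|w|^2+C\int|F|\,(|Aw|+|w|).
\]
Finally, $F$ and $w$ vanish where $\rho<1$, and elsewhere
\begin{align*}
|F|&\leq Ce^\phi(|u|+|\nabla u|)\bigl(\1_{\{\rho<2\}}+L^{-1}\1_{\{L<r<2L\}}\bigr),\\
|Aw|+|w|&\leq C(1+\alpha)\,\rho\,e^\phi(|u|+|\nabla u|).
\end{align*}
Since $\rho\leq 3r/2$, the term containing $L^{-1}$ contributes $o(1)$ as $L\to\infty$. The region $\{1<\rho<2\}$ contributes at most $C(1+\alpha)^2e^{4\alpha}$ to each integral. Letting $L\to\infty$ gives \eqref{eqn:weighted}.
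\end{proof}

We will use the bounded weights
\[
\Phi_{\alpha,S}(s)=\frac{S\alpha s}{S+\alpha s},\qquad\alpha>0,\quad S>0.
\]
With $\lambda=\alpha s/S$, their derivatives satisfy
\[
\Phi_{\alpha,S}'=\frac{\alpha}{(1+\lambda)^2},\qquad
s|\Phi_{\alpha,S}''|=\frac{2\alpha\lambda}{(1+\lambda)^3},\qquad
s^2|\Phi_{\alpha,S}'''|=\frac{6\alpha\lambda^2}{(1+\lambda)^4},
\]
and so \eqref{eqn:Phi} holds with $\beta=\alpha$. Also, $\Phi_{\alpha,S}(s)$ is an increasing function of $\alpha s$, is at most $\min(S,\alpha s)$, and increases to $\alpha s$ as $S\to\infty$.

\subsection{Exponential decay}

The inequality \eqref{eqn:weighted} gives no control where $t$ is small, that is, near $\partial\Gamma_\eps$. We handle that region by widening the cone.

\begin{lem}\label{lem:exponential}
There is an $a>0$ such that $e^{ar}u\in L^2(\Gamma_{\eps_*})$.
\end{lem}

\begin{proof}
Let $S>0$. For $0<\alpha\leq1$ and $\eps_*\leq\eps\leq3\eps_*$, put
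\[
I(\alpha,\eps)=\int_{\Gamma_\eps}e^{2\Phi_{\alpha,S}(\rho_\eps)}|u|^2 .
\]
This is finite, so Lemma~\ref{lem:weighted} applies with $\Phi=\Phi_{\alpha,S}$ and $\beta=\alpha$. Where $\rho_\eps\geq2/\alpha$, we have $\alpha^2+\alpha/\rho_\eps+1/\rho_\eps^2\leq3\alpha^2$. Where $\rho_\eps\leq2/\alpha$, we have $\Phi_{\alpha,S}(\rho_\eps)\leq2$. Therefore
\[
\int_{\Gamma_\eps}(t^3-3C_1\alpha^2)\,e^{2\Phi_{\alpha,S}(\rho_\eps)}|u|^2\leq C,
\]
with $C$ independent of $\alpha$, $\eps$ and~$S$. Let $K=3C_1+1$ and $\delta=\delta(\alpha)=(K\alpha^2)^{1/3}$. Then $t^3-3C_1\alpha^2\geq\alpha^2-K\alpha^2\1_{\{t<\delta\}}$.

If $0<t<\delta$, then $\rho_{\eps+\delta}=\rho_\eps+\delta r\geq2\rho_\eps$, and so
\[
\Phi_{\alpha,S}(\rho_\eps)\leq\Phi_{\alpha/2,S}(\rho_{\eps+\delta}).
\]
Thus, provided that $\eps+\delta(\alpha)\leq3\eps_*$,
\begin{equation}\label{eqn:recursion}
I(\alpha,\eps)\leq K\,I\bigl(\alpha/2,\,\eps+\delta(\alpha)\bigr)+C\alpha^{-2}.
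\end{equation}

Let $\alpha_j=2^{-j}\alpha_0$, where $\alpha_0\in(0,1]$ is fixed so small that $\sum_{j\geq0}\delta(\alpha_j)\leq\eps_*$. Let $\eps_0=2\eps_*$ and $\eps_{j+1}=\eps_j+\delta(\alpha_j)$, so that $\eps_j\leq3\eps_*$ for all~$j$. Applying \eqref{eqn:recursion} $J$ times gives
\[
I(\alpha_0,2\eps_*)\leq C(4K)^J\bigl(1+I(\alpha_J,\eps_J)\bigr),
\]
with $C$ independent of $J$ and~$S$. If $r\leq2^J$, then $\alpha_J\rho_{\eps_J}\leq2$. So by \eqref{eqn:polynomial},
\[
I(\alpha_J,\eps_J)\leq C+C_s\,e^{2S}2^{-sJ}.
\]
Fix $s$ with $2^s\geq(8K)^2$, and take $S=J\log(8K)$. Then $I(\alpha_J,\eps_J)\leq C$, and hence $I(\alpha_0,2\eps_*)\leq C(4K)^J$.

On $\Gamma_{\eps_*}$ we have $\rho_{2\eps_*}\geq\eps_*r$. If in addition $\alpha_0\eps_*r\geq S$, then $2\Phi_{\alpha_0,S}(\rho_{2\eps_*})\geq S$. Therefore
\[
\int_{\Gamma_{\eps_*}\cap\{\alpha_0\eps_*r\geq J\log(8K)\}}|u|^2\leq Ce^{-S}(4K)^J=C\,2^{-J}
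\]
for every integer $J\geq1$. This proves the lemma.
\end{proof}

\subsection{Decay at every exponential rate}

From now on $\rho=\rho_{\eps_*}$ and $t=\rho/r$. Fix $\alpha\geq1$ and let $\delta=a/\alpha$, with $a$ as in Lemma~\ref{lem:exponential}. Choose $\beta\in(0,1]$ and $R\geq2$ such that
\[
C_1\Bigl(\alpha\beta+\frac\alpha R+\frac1{R^2}\Bigr)\leq\frac{\delta^3}2 .
\]
Suppose that $0\leq\lambda\leq\alpha-\beta$ and $e^{\lambda\rho}u\in L^2(\Gamma_{\eps_*})$. Then Lemma~\ref{lem:weighted} applies to $\Phi(s)=\lambda s+\Phi_{\beta,S}(s)$.

On the set $E=\{t\geq\delta,\ \rho>R\}$, the coefficient in \eqref{eqn:weighted} is at least $\delta^3/2$. On $\Gamma_{\eps_*}\setminus E$ we have $\Phi(\rho)\leq\alpha\rho\leq\max(ar,\alpha R)$. By Lemma~\ref{lem:exponential}, the integral of $e^{2\Phi(\rho)}|u|^2$ over $\Gamma_{\eps_*}\setminus E$ is therefore bounded independently of~$S$. By \eqref{eqn:weighted}, so is the integral over~$E$. Letting $S\to\infty$, we find that $e^{(\lambda+\beta)\rho}u\in L^2(\Gamma_{\eps_*})$.

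Starting from $\lambda=0$, finitely many such steps give $e^{(\alpha-1)\rho}u\in L^2(\Gamma_{\eps_*})$. Since $\alpha$ is arbitrary and $\rho\geq y$, Lemma~\ref{lem:decay} is proved.

\section{Proof of Theorem~\ref{thm:Rellich}}\label{sec:Rellich}

The hypotheses are invariant under vertical translation, so we may assume that $y_0=0$. Let $\alpha\geq1$. By Lemma~\ref{lem:decay} and the Caccioppoli inequality, $e^{\alpha y}(|u|+|\nabla u|)\in L^2(\{y>1\})$.

Let $\chi$ be as in the proof of Lemma~\ref{lem:weighted}. Put $\theta=\chi(y)\zeta_L$, $w=\theta e^{\alpha y}u$ and $Z=e$, so that $Aw=2\partial_yw$. Then
\[
\Delta w+qw=\alpha Aw-\alpha^2w+F,\qquad F=e^{\alpha y}(2\nabla\theta\cdot\nabla u+u\Delta\theta).
\]
By \eqref{eqn:Morawetz} and \eqref{eqn:p}, $\alpha\|Aw\|_{L^2}\leq\|F\|_{L^2}$. Let $L\to\infty$. Since $\chi'$ is supported in $[1,2]$, we obtain
\[
\bigl\|\partial_y\bigl(\chi(y)e^{\alpha y}u\bigr)\bigr\|_{L^2}\leq Ce^{2\alpha},
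\]
with $C$ independent of~$\alpha$. Integrating upward from $y=1$ gives
\[
\|u\|_{L^2(\{3<y<Y\})}\leq CYe^{-\alpha}\qquad\text{for all }Y>3.
\]
Letting $\alpha\to\infty$, we see that $u=0$ where $y>3$.

The set $\Sigma\cap V$ is a Lipschitz graph domain, so it is connected and meets $\{y>3\}$. In it, $u\in H^2_{loc}$ and $|\Delta u|\leq C|u|$. Such a function vanishes identically if it vanishes on a nonempty open subset; see \cite[Appendix to Section~XIII.13]{ReeS78}. Thus $u=0$ in $\Sigma$, and Theorem~\ref{thm:Rellich} is proved.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $\Omega$, $V$ and $R_0$ be as in Theorem~\ref{thm:main}. Solutions of the Dirichlet problem in $\Omega$ belong to $\D(\{r>R_0\})$, and $\mu_u$ will denote the measure on $\{r>R_0\}$ given by Lemma~\ref{lem:R}. For these solutions, \eqref{eqn:energy} and the Caccioppoli inequality hold in all of~$\R^d$.

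\subsection{Uniqueness}

\begin{lem}\label{lem:unique}
Let $k>0$. Suppose that $u\in H^1_{loc}(\R^d)$ vanishes outside $\Omega$, that $\Delta u+k^2u=0$ in $\Omega$, and that $\int_{\Gamma_\eps\cap B_T}|u|^2=o(T)$ for some $\eps\in(0,1/\Lambda]$. Then $u=0$.
\end{lem}

\begin{proof}
If $y_0$ is large, then $\Sigma=\Gamma_\eps+y_0e$ is contained in $\Gamma_\eps\setminus\overline{B_{R_0}}$. By Theorem~\ref{thm:Rellich}, $u=0$ in $\Sigma$. Since $u$ is analytic in the connected set $\Omega$, it vanishes there.
\end{proof}

Let $u$ solve \eqref{eqn:problem}--\eqref{eqn:Sommerfeld} with $f=0$. Testing the equation against $(T-r)_+\bar u$ and taking imaginary parts gives $\im\int_{B_T}\bar u\,\partial_ru=0$. Hence
\[
\int_{B_T}|\partial_ru|^2+k^2|u|^2=\int_{B_T}|\partial_ru-iku|^2=o(T),
\]
and $u=0$ by Lemma~\ref{lem:unique}.

\subsection{The resolvent estimate}

Fix a compact interval $I\subset(0,\infty)$. In this subsection we consider functions $u$ such that
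\begin{equation}\label{eqn:resolvent}
u\in H^1_0(\Omega),\quad\Delta u+(\lambda+i\eta)u=f,\quad\lambda\in I,\quad0<\eta\leq1,\quad\|f\|_\B<\infty.
\end{equation}
Constants may depend on $\Omega$ and~$I$. Note that $\int|f|(|u|+|\nabla u|)\leq C\|f\|_\B N(u)$. Testing the equation against $\bar u$, and taking first imaginary and then real parts, gives
\begin{equation}\label{eqn:absorption}
\eta\|u\|_{H^1}^2\leq C\|f\|_\B N(u).
\end{equation}

\begin{lem}\label{lem:apriori}
There are constants $C$ and $R$ such that \eqref{eqn:resolvent} implies
\[
N(u)^2+\mu_u(\{r>3R_0\})+\int_{\{r>3R_0\}}\frac{|\nabla_\perp u|^2}r\leq C\|f\|_\B^2+C\int_{B_R}|u|^2 .
\]
\end{lem}

\begin{proof}
For $T\geq1$, let $h=r+(T^2+r^2)^{1/2}$. Then $|\nabla h|\leq2$ and $|\nabla^jh|\leq Cr^{1-j}$ for $1\leq j\leq 4$, uniformly in~$T$. Moreover,
\[
\nabla^2h[\xi]\geq\frac{|\Pi\xi|^2}r+\frac{|\xi|^2}{3T}\1_{B_T}.
\]
Let $0\leq\chi\leq1$ be smooth, equal to $0$ in $B_{2R_0}$ and to $1$ outside $B_{3R_0}$. Put $Z=\chi\zeta_L(\nabla h+3\Lambda e)$. By \eqref{eqn:cone}, $Z-\chi\zeta_Le\in\K$, and so $\RR_Z(u,u)\geq\int\chi\zeta_L\,d\mu_u$.

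Insert $\Delta u=f-i\eta u-\lambda u$ in \eqref{eqn:R:2}. The term containing $\lambda$ vanishes by \eqref{eqn:p}, and the term containing $\eta$ is bounded using \eqref{eqn:absorption}. Terms in which $\chi$ is differentiated are bounded by $C\|u\|_{H^1(B_{3R_0})}^2$. Those in which $\zeta_L$ is differentiated tend to zero as $L\to\infty$, because $u\in H^1$. We conclude that
\begin{equation}\label{eqn:Q}
\mu_u(\{r>3R_0\})+\int_{\{r>3R_0\}}\frac{|\nabla_\perp u|^2}r+\sup_{T\geq1}\frac1T\int_{B_T}|\nabla u|^2\leq CQ,
\end{equation}
where
\[
Q=\|f\|_\B N(u)+\int_{B_{3R_0}}|\nabla u|^2+\int\frac{|u|^2}{(1+r)^3}.
\]
By \eqref{eqn:energy} with $m=\zeta_T$,
\[
\frac\lambda T\int_{B_T}|u|^2\leq\frac1T\int_{B_{2T}}|\nabla u|^2+\frac C{T^3}\int_{B_{2T}}|u|^2+C\|f\|_\B N(u)\leq CQ .
\]
Thus $N(u)^2\leq CQ$. On the other hand, by the Caccioppoli inequality, if $R\geq6R_0$ then
\[
Q\leq\|f\|_\B N(u)+C\|f\|_\B^2+C\int_{B_R}|u|^2+CR^{-2}N(u)^2 .
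\]
Since $N(u)<\infty$, for large $R$ we may absorb the terms containing $N(u)$. Together with \eqref{eqn:Q}, this proves the lemma.
\end{proof}

\begin{lem}\label{lem:resolvent}
There is a constant $C$ such that \eqref{eqn:resolvent} implies $N(u)\leq C\|f\|_\B$.
\end{lem}

\begin{proof}
If not, there are $u_j$, $f_j$, $\lambda_j$, $\eta_j$ as in \eqref{eqn:resolvent} with $N(u_j)=1$ and $\|f_j\|_\B\to0$. After passing to a subsequence, $\lambda_j\to k^2\in I$, and $u_j\to u$ weakly in $H^1_{loc}(\R^d)$ and strongly in $L^2_{loc}(\R^d)$. By Lemma~\ref{lem:apriori}, $u\neq0$. By \eqref{eqn:absorption}, $\eta_j\|u_j\|_{H^1}^2\to0$. In particular $\eta_j\to0$, and so $\Delta u+k^2u=0$ in~$\Omega$.

Apply Lemma~\ref{lem:cone} to $u_j$ with $q=\lambda_j$, $\eps'=1/\Lambda$ and $\eps=\eps'/2$, and with $T$ so large that $cT>R_0$. Since $\Delta u_j+\lambda_ju_j=f_j-i\eta_ju_j$, we obtain
\[
\int_{\Gamma_\eps\cap\{T<r<2T\}}|u_j|^2\leq CT\bigl(T^{-2}+\|f_j\|_\B+\eta_j\|u_j\|_{H^1}^2\bigr).
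\]
Let $j\to\infty$ and sum over dyadic values of~$T$. This shows that $u\in L^2(\Gamma_\eps)$. By Lemma~\ref{lem:unique}, $u=0$, a contradiction.
\end{proof}

Let $H$ be the nonnegative Dirichlet Laplacian of~$\Omega$. If $\|f\|_\B<\infty$, Lemma~\ref{lem:resolvent} bounds $\langle(H-\lambda-i\eta)^{-1}f,f\rangle$ uniformly for $\lambda\in I$ and $0<\eta\leq1$. By Stone's formula, the spectral measure of $f$ has a locally bounded density on $(0,\infty)$. Such functions $f$ are dense in $L^2(\Omega)$. Also, $0$ is not an eigenvalue, since the extension by zero of an eigenfunction would be constant. This proves the last assertion of Theorem~\ref{thm:main}.

\subsection{Existence and the radiation condition}

Fix $k>0$ and $f$ with $\|f\|_\B<\infty$, and let $u_\eta$ be as in Theorem~\ref{thm:main}. By Lemma~\ref{lem:resolvent}, every sequence $\eta_j\to0^+$ has a subsequence along which $u_j=u_{\eta_j}$ converges in $L^2_{loc}(\R^d)$. By the Caccioppoli inequality applied to differences, it converges in $H^1_{loc}(\R^d)$. The limit $u$ solves \eqref{eqn:problem} and satisfies $N(u)\leq C\|f\|_\B$.

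\begin{lem}\label{lem:radiation}
Every such limit $u$ satisfies the second condition in \eqref{eqn:main}.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:apriori} and~\ref{lem:resolvent}, the quantities
\[
N(u_j),\qquad\mu_{u_j}(\{r>3R_0\}),\qquad\int_{\{r>3R_0\}}r^{-1}|\nabla_\perp u_j|^2
\]
are bounded uniformly in~$j$. By \eqref{eqn:R}, $\mu_{u_j}\to\mu_u$ as distributions. So the same three quantities are finite for~$u$, and therefore
\[
E(T)=\frac1T+\|f\1_{\{r>T\}}\|_\B+\mu_u(\{r>T/2\})^{1/2}+\biggl(\int_{\{r>T\}}\frac{|\nabla_\perp u|^2}r\biggr)^{1/2}
\]
tends to zero as $T\to\infty$.

Let $\kappa=(k^2+i\eta_j)^{1/2}$, with $\im\kappa>0$, and let $\tau=\kappa-k$. We take $j$ so large that $|\tau|\leq2\im\tau$. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $(-\infty,1]$, $\psi=1$ on $[5,\infty)$ and $\psi'>0$ on $[2,4]$. For $L>T>6R_0$, define the radial function
\[
\omega=\psi(r/T)\,\zeta_L\,e^{i\tau r}.
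\]
Writing $\omega'=\partial_r\omega$, we have
\begin{equation}\label{eqn:omega}
|\omega|\leq1,\qquad|\omega'|+|\tau\omega|\leq C/r .
\end{equation}
Below, $O(E(T))$ denotes a quantity bounded by $CE(T)$, with $C$ independent of $j$, $L$ and~$T$.

Let $\ell=(d-1)/2$ and $D=\partial_r+\ell/r$. Put
\begin{gather*}
b_{11}=Du_j\,D\bar u,\qquad b_{10}=(Du_j)\,\bar u,\qquad b_{01}=u_j\,D\bar u,\qquad b_{00}=u_j\bar u,\\
b_\perp=\nabla_\perp u_j\cdot\nabla_\perp\bar u+\ell(\ell-1)r^{-2}u_j\bar u .
\end{gather*}
Take $Z=\omega\widehat X$ in \eqref{eqn:R}. Then $\nabla Z=\omega'\widehat X\otimes\widehat X+(\omega/r)\Pi$ and $\Div Z=\omega'+2\ell\omega/r$. We apply \eqref{eqn:Green} to the term $2\ell\int(\omega/r)\nabla u_j\cdot\nabla\bar u$, once for $u_j$ and once for~$u$. This gives
\begin{multline*}
\RR_Z(u_j,u)=-\int\omega'\,\partial_ru_j\,\partial_r\bar u-\int\omega\,\bigl(\Delta u_j\,D\bar u+Du_j\,\Delta\bar u\bigr)\\
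+\int\Bigl(\omega'-\frac{2\omega}r\Bigr)\nabla_\perp u_j\cdot\nabla_\perp\bar u-\ell\int\Bigl(\frac\omega r\Bigr)'\partial_r(u_j\bar u).
\end{multline*}
The left side is $O(E(T))$ by \eqref{eqn:CS}. This is the reason for pairing $u_j$ with~$u$: we need only that $\mu_{u_j}$ has bounded mass, and not that its tails are uniformly small. By \eqref{eqn:omega} and the Cauchy--Schwarz inequality, the third integral on the right is also $O(E(T))$. The fourth integral, and the error made by replacing $\partial_r$ with $D$ in the first, are at most
\[
C\int_{\{r>T\}}r^{-2}(|u_j|+|\nabla u_j|)(|u|+|\nabla u|)\leq C/T .
\]
Since $\Delta u_j=f-\kappa^2u_j$ and $\Delta u=f-k^2u$, we have shown that
\begin{equation}\label{eqn:b1}
\int\omega'b_{11}-\omega\,(k^2b_{10}+\kappa^2b_{01})=O(E(T)).
\end{equation}

Next, an integration by parts in $r$ shows that
\[
\int\omega\,\nabla u_j\cdot\nabla\bar u=\int\omega\,(b_{11}+b_\perp)+\frac\ell r\,\omega'b_{00}.
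\]
Testing the equation for $u_j$ against $\omega\bar u$, and the equation for $\bar u$ against $\omega u_j$, we therefore obtain
\begin{align}
\int\omega'b_{10}+\omega\,(b_{11}+b_\perp-\kappa^2b_{00})&=O(E(T)),\label{eqn:b2}\\
\int\omega'b_{01}+\omega\,(b_{11}+b_\perp-k^2b_{00})&=O(E(T)).\label{eqn:b3}
\end{align}
Finally, $\int\Div(u_j\bar u\,Z)=0$, that is,
\begin{equation}\label{eqn:b4}
\int\omega'b_{00}+\omega\,(b_{10}+b_{01})=0 .
\end{equation}

Let
\[
P_j=(Du_j-i\kappa u_j)\,\overline{(Du-iku)}=b_{11}+ikb_{10}-i\kappa b_{01}+k\kappa b_{00}.
\]
Multiply \eqref{eqn:b1}, \eqref{eqn:b2}, \eqref{eqn:b3} and \eqref{eqn:b4} by $1$, $ik$, $-i\kappa$ and $k\kappa$, respectively, and add. The coefficient of $\omega'$ is $P_j$. The coefficient of $\omega$ is
\[
-i\tau(b_{11}+b_\perp)+k\tau b_{10}-\kappa\tau b_{01}-ik\kappa\tau b_{00}=-i\tau(P_j+b_\perp).
\]
By \eqref{eqn:omega}, $\tau\int\omega b_\perp=O(E(T))$. Since $\omega'-i\tau\omega=e^{i\tau r}\partial_r(\psi(r/T)\zeta_L)$, we conclude that
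\[
\int e^{i\tau r}\,\partial_r\bigl(\psi(r/T)\zeta_L\bigr)\,P_j=O(E(T)).
\]
Let $L\to\infty$; the term containing $\partial_r\zeta_L$ tends to zero because $\im\tau>0$. The remaining integral is over a bounded set, so we may let $j\to\infty$. This yields
\[
\frac1T\int\psi'(r/T)\,|Du-iku|^2\leq CE(T).
\]
Because $N(u)<\infty$, we may replace $D$ by $\partial_r$ at a cost of $O(T^{-2})$. Adding the tangential derivatives, we find that
\[
\frac1T\int_{\{2T<r<4T\}}|\nabla u-ik\widehat Xu|^2\leq CE(T)+CE(T)^2\to0 .
\]
Summing over dyadic annuli proves the lemma.
\end{proof}

By Lemma~\ref{lem:radiation}, each subsequential limit of $u_\eta$ solves \eqref{eqn:problem}--\eqref{eqn:Sommerfeld} and satisfies \eqref{eqn:main}. By uniqueness these limits coincide, and so $u_\eta$ converges as $\eta\to0^+$. Theorem~\ref{thm:main} is proved.

\end{document}
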